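\documentclass[11pt,reqno]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\gm}{\mathfrak g}
\newcommand{\fX}{\mathfrak X}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\spn}{span}

\title[Unmarked simple length spectra]{Unmarked simple length spectra of negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

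\begin{document}

\begin{abstract}
We describe almost all coincidences between the lengths of simple closed geodesics on two closed surfaces of variable negative curvature. Outside a set of arbitrarily small density, they are induced by finitely many homeomorphisms. Hence the unmarked simple length spectrum determines the genus and, piece by piece, the marked simple length spectrum. The pieces are unavoidable: we construct uncountably many metrics with the same unmarked simple length spectrum and inequivalent marked ones. In constant curvature, a positive proportion of common simple lengths already forces an isometry. The proofs use convexity in train track coordinates, a Diophantine estimate for the derivative of length, and rigidity of the curve complex.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed oriented surface of genus $g\ge2$ with a smooth Riemannian metric of negative curvature. For an essential closed curve $\gamma$ we write $\ell_X(\gamma)$ for the length of its geodesic representative. Otal \cite{otal} and Croke \cite{croke} proved that the function $\ell_X$ determines the metric. There are two natural ways to ask for more.

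The first is to use fewer curves. Cantrell and Reyes \cite[Thm.~1.4]{CR} showed, in great generality, that two normalised length functions which differ can only be close on a set of conjugacy classes with a smaller exponential growth rate. The second is to forget which length belongs to which curve. Rigidity then fails, by the examples of Vign\'eras \cite{vigneras} and Sunada \cite{sunada}, although it holds for generic hyperbolic surfaces \cite{wolpert}.

A well-known problem does both at once. Let $\cS(X)\subset\R$ be the set of lengths of the \emph{simple} closed geodesics of $X$. The number of these geodesics of length at most $L$ is comparable to $L^{6g-6}$ \cite{mirzakhani}, so exponential growth rates do not see them. What does $\cS(X)$ know about $X$?

For hyperbolic surfaces, it is asked in \cite{maungchang} and conjectured in \cite{ALLX} that the simple lengths, with multiplicities, determine the isometry class. The problem is recalled as open in the introduction of \cite{CR}. The answer is positive for one-holed tori \cite{BuS}. Baik, Choi and Kim \cite{BCK} proved it for generic surfaces, building on work of McShane and Parlier \cite{MP}; see also \cite{BLS}. Many isospectral pairs of Sunada are distinguished by their simple lengths \cite{maungchang,ALLM}. These works concern constant curvature, where one has trace identities and a finite dimensional space of metrics.

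In variable curvature the metric cannot be recovered, because the simple geodesics are nowhere dense \cite{BS}. The most one can hope to recover is the \emph{marked} simple length spectrum, that is, the restriction of $\ell_X$ to simple curves, up to a homeomorphism. In this paper we show that this hope is correct piece by piece, for every negatively curved metric, and that it is false globally.

\subsection{Coincidences of simple lengths}
All surfaces below are closed, connected and oriented. Homeomorphisms may reverse orientation. Our main result says that nearly every coincidence of simple lengths, even an approximate one, has a topological explanation.

\begin{theorem}\label{thm.main}
Let $X$ be a negatively curved surface of genus $g$ and let $Y$ be a negatively curved surface of genus at most $g$. There is $q=q(g)$ such that for every $\ep>0$ there is a finite set $F$ of homeomorphisms $X\to Y$ with the following property. For all large $L$, all but at most $\ep L^{6g-6}$ of the simple closed geodesics $\gamma$ on $X$ with $\ell_X(\gamma)\le L$ satisfy: if $\gamma'$ is a simple closed geodesic on $Y$ and
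\begin{equation}\label{eq.close}
|\ell_X(\gamma)-\ell_Y(\gamma')|\le \exp\big(-|\log \ell_X(\gamma)|^{q}\big),
\end{equation}
then $\gamma'$ is homotopic to $\phi(\gamma)$ for some $\phi\in F$.
\end{theorem}

The set $F$ is empty when the genera differ. There is no genericity assumption, and the two metrics need not be close. The theorem can be seen as an unmarked counterpart, for simple curves, of the result of Cantrell and Reyes.

The function $\ell_X$ extends continuously to the space $\ML(X)$ of measured laminations, which carries the Thurston measure. For a homeomorphism $\phi:X\to Y$ consider the closed cone
\[
\cK_\phi=\{\lambda\in\ML(X):\ell_Y(\phi\lambda)=\ell_X(\lambda)\}.
\]
Only countably many cones arise, since $\cK_\phi$ depends only on the isotopy class of $\phi$.

\begin{corollary}\label{cor.pieces}
Let $X$ and $Y$ be as in Theorem \ref{thm.main}.
\begin{enumerate}
\item If $\#\{\gamma\text{ simple}:\ell_X(\gamma)\le L,\ \ell_X(\gamma)\in\cS(Y)\}$ is not $o(L^{6g-6})$, then $X$ and $Y$ have the same genus and some $\cK_\phi$ has positive measure.
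\item If $\cS(X)\subset\cS(Y)$, then the cones $\cK_\phi$ cover $\ML(X)$ up to a null set.
\end{enumerate}
\end{corollary}

\subsection{Flexibility}
It would be natural to expect that a single homeomorphism suffices in Corollary \ref{cor.pieces}(2). This is not so, even with multiplicities and close to constant curvature.

\begin{theorem}\label{thm.flex}
In every genus $g\ge2$ there is a hyperbolic metric each of whose $C^\infty$ neighbourhoods contains an uncountable family of negatively curved metrics such that:
\begin{enumerate}
\item they all have the same simple lengths, counted with multiplicity; and,
\item no two have marked simple length spectra related by a homeomorphism.
\end{enumerate}
\end{theorem}

\subsection{Constant curvature}
For hyperbolic metrics one piece determines everything. We therefore obtain the conjecture mentioned above, without multiplicities and from a thin part of the data.

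\begin{corollary}\label{cor.hyp}
Let $X$ and $Y$ be hyperbolic surfaces of genus $g$ and at most $g$, respectively. If they are not isometric, then only $o(L^{6g-6})$ simple closed geodesics of length at most $L$ on $X$ have their length in $\cS(Y)$. In particular, $\cS(X)=\cS(Y)$ implies that $X$ and $Y$ are isometric.
\end{corollary}

The proof of Theorem \ref{thm.main} has three steps.
\begin{enumerate}
\item In train track coordinates, length is convex and is linear up to an error $e^{-cn}$ on each of polynomially many cells. We also bound its failure to be linear from below (Proposition \ref{prop.convex}).
\item On most cells the approximating linear form has no small integer relation (Proposition \ref{prop.dioph}). This forces most coincidences to come from finitely many rational linear maps (Proposition \ref{prop.linear}).
\item A linear map that preserves length on a set of positive measure is shown, after renormalising at density points, to preserve disjointness of curves. It is then induced by a homeomorphism, up to a scalar (Proposition \ref{prop.geometric}).
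\end{enumerate}

Several ingredients have predecessors. The polynomial count in Step (1) is in essence that of Birman and Series \cite{BS}. McShane and Rivin \cite{MR} observed the extreme flatness of length on the punctured torus. Convexity of length is known, and we prove it by smoothing crossings, as in \cite{MGT}. Step (2) uses a principle of Bombieri and Pila \cite{BP}, that a very good approximate relation between integer points is exact. Lemma \ref{lem.aperiodic} is in the spirit of Kerckhoff \cite{kerckhoff}. Recovering the curve complex from the convex geometry of length is the idea behind the infinitesimal rigidity of the Thurston metric \cite{HOP,pan}.

\begin{remark*}
We obtain no rate for the exceptional set in Theorem \ref{thm.main}, and we do not decide whether Theorem \ref{thm.flex} has a real analytic version. Our methods are specific to surfaces. They make no progress on marked length spectrum rigidity in higher dimensions.
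\end{remark*}

\subsection*{Organisation}
Section \ref{sec.prelim} contains background on train tracks and cross ratios. Steps (1), (2) and (3) are carried out in Sections \ref{sec.length}, \ref{sec.linear} and \ref{sec.homeo}, and Theorem \ref{thm.main} is proved at the end of Section \ref{sec.homeo}. In Section \ref{sec.app} we deduce the corollaries and prove Theorem \ref{thm.flex}.

\section{Preliminaries}\label{sec.prelim}

The letters $C,c$ denote positive constants that may change from line to line. Unless we say otherwise they depend only on the surfaces and on the chosen train tracks.

\subsection{Train tracks}
We work with complete trivalent train tracks $\tau$ on $X$. Such a track has $N=18g-18$ branches. Let $V\subset\R^N$ be the space of solutions of the switch conditions, of dimension $d=6g-6$. Let $\Lambda=V\cap\Z^N$, and let $\cC=\cC(\tau)\subset V$ be the cone of non-negative solutions, or \emph{weights}. We write $|x|$ for the $\ell^1$ norm and put $B=\{x\in\cC:|x|\le1\}$. For $E\subset\cC$, the \emph{measure} $m(E)$ is the Lebesgue measure of $E\cap B$.

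We use the following standard facts, see \cite{PH,mosher} for the first three and \cite{masur,kerckhoff} for the last.
\begin{enumerate}
\item[(T1)] The natural map $\cC\to\ML(X)$ is an embedding. It takes integer weights to multicurves and Lebesgue measure to a multiple of the Thurston measure. Finitely many such cones cover $\ML(X)$. In these charts a homeomorphism acts piecewise linearly, with finitely many rational pieces.
\item[(T2)] Train paths lift to embedded uniform quasi-geodesics in $\widetilde X$. Two lifts meet in a connected set, and two rays with the same endpoint at infinity eventually coincide.
\item[(T3)] The Thurston form $\omega$ on $V$ is antisymmetric and non-degenerate. On multicurves it counts intersection points with signs, so $|\omega(x,y)|\le Ci(x,y)$, where $i$ is the geometric intersection number.
\item[(T4)] Almost every measured lamination is maximal, minimal and uniquely ergodic. Such a lamination has zero intersection number only with its own multiples.
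\end{enumerate}
A weight is \emph{generic} if it is as in (T4) and lies in no proper rational subspace of $V$. Almost every weight is generic.

A \emph{word} is a finite train path $w=e_1\cdots e_n$, where the letters $e_j$ are oriented branches, and $|w|=n$ is its length. Suppose that $w$ can be continued backwards by two letters $a_L,a_R$ and forwards by two letters $b_L,b_R$, labelled left and right as seen when travelling along $w$. We call $a_Lwb_R$ and $a_Rwb_L$ the \emph{crossing pair along $w$}. By (T2), two bi-infinite train paths in $\widetilde X$ have linked endpoints if and only if, possibly after reversing one, they contain the two words of a crossing pair over the same lift of $w$.

Given $x\in\cC$, replace each branch $e$ by a foliated band of width $x_e$. Let $N_u(x)$ be the transverse measure of the leaf segments that follow the word $u$. These segments form an interval, the intersection of the bands of $u$ laid end to end. Hence:
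\begin{equation}\label{eq.forms}
\parbox{0.85\textwidth}{$N_u$ is the positive part of a minimum of linear forms whose coefficients are integers of size at most $C|u|$.}
\end{equation}
Also $\sum_{|u|=n}N_u(x)=2|x|$ for every $n$. We say that $u$ \emph{occurs} in $x$ if $N_u(x)>0$. We say that $x$ and $y$ \emph{cross along $w$} if one word of the crossing pair along $w$ occurs in $x$ and the other in $y$. No weight crosses itself, and $i(x,y)=0$ if and only if $x$ and $y$ cross along no word.

\subsection{Cross ratios}
Fix $o\in\widetilde X$ and let $(\cdot|\cdot)$ be the Gromov product based at $o$. Following Otal \cite{otal}, for $\eta,\eta',\xi,\xi'\in\partial\widetilde X$ with $\{\eta,\eta'\}\cap\{\xi,\xi'\}=\emptyset$ we put
\[
[\eta,\eta';\xi,\xi']=2\big((\eta|\xi')+(\eta'|\xi)-(\eta|\xi)-(\eta'|\xi')\big).
\]
This is the limit of $d(p,q)+d(p',q')-d(p,q')-d(p',q)$ as $p,p',q,q'$ tend to $\eta,\eta',\xi,\xi'$.

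\begin{lemma}\label{lem.cross}
Suppose that train paths from $\eta$ to $\xi$ and from $\eta'$ to $\xi'$ contain the two words of a crossing pair over the same lift of $w$. Then $[\eta,\eta';\xi,\xi']\ge e^{-C|w|}$.
\end{lemma}

\begin{proof}
The two geodesics meet, at an angle $\vartheta$ say. They pass within a bounded distance of the lift of $w$. By (T2) and compactness, two train rays that separate at a switch diverge at a uniform rate. So the distance between the geodesics is at least $1$, and larger than it is along $w$, at bounded distance beyond either end of $w$. By convexity of this distance they meet within $C|w|$ of $w$. Geodesics diverge at most exponentially, so $\vartheta\ge e^{-C|w|}$. The broken geodesics from $\eta$ to $\xi'$ and from $\eta'$ to $\xi$ through the meeting point turn by $\vartheta$. Cutting their corners shows that the cross ratio is at least $c\vartheta^2$.
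\end{proof}

For a non-trivial deck transformation $\alpha$, let $\alpha^\pm$ be its attracting and repelling points. If $(\alpha\beta)^+$ and $(\beta\alpha)^+$ are distinct from $\alpha^-$ and $\beta^-$, then
\begin{equation}\label{eq.product}
\ell_X(\alpha)+\ell_X(\beta)-\ell_X(\alpha\beta)=[\alpha^-,\beta^-;(\alpha\beta)^+,(\beta\alpha)^+].
\end{equation}
Indeed, let $b_\zeta$ be the Busemann function vanishing at $o$, and put $h(\alpha,\zeta)=b_\zeta(\alpha^{-1}o)$. The change of base point formula for Gromov products gives
\[
h(\alpha,\zeta)=\ell_X(\alpha)+2(\alpha\zeta|\alpha^-)-2(\zeta|\alpha^-).
\]
Now use $\ell_X(\alpha\beta)=h(\alpha,(\beta\alpha)^+)+h(\beta,(\alpha\beta)^+)$, together with $\alpha(\beta\alpha)^+=(\alpha\beta)^+$ and $\beta(\alpha\beta)^+=(\beta\alpha)^+$.

\section{The length function of a train track}\label{sec.length}

Fix a track $\tau$ on $X$. For an integer weight $x$ let $\ell(x)$ be the length of the corresponding multicurve. By (T2), $c|x|\le\ell(x)\le C|x|$.

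\subsection{Convexity}
Given an integer weight $x$, place $x_e$ \emph{strands} over each of the two orientations of each branch $e$. A \emph{routing} of $x$ is a permutation $\pi$ of the strands such that the letters under $s$ and $\pi(s)$ always form a word. The cycles of $\pi$ are closed train paths. Let $\ell(\pi)$ be half the sum of their translation lengths, and let $N_u(\pi)$ be the number of strands from which $\pi$ reads the word $u$. The multicurve of $x$, run in both directions, is a routing with length $\ell(x)$ and word counts $N_u(x)$. The disjoint union of routings of $x$ and $y$ is a routing of $x+y$.

\begin{lemma}\label{lem.routing}
There is a function $\psi$ on words such that the following hold for every routing $\pi$ of every integer weight $x$.
\begin{enumerate}
\item $\big|\ell(\pi)-\sum_{|u|=n}\psi(u)N_u(\pi)\big|\le Ce^{-cn}|x|$ for all $n\ge1$.
\item If $\pi$ does not read both words of any crossing pair along a word of length at most $n-2$, then $N_u(\pi)=N_u(x)$ whenever $|u|\le n$.
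\item If $\pi$ reads both words of the crossing pair along $w$, then there is a routing $\pi'$ of $x$ that reads each of them once less and has $\ell(\pi')\le\ell(\pi)-e^{-C|w|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift a train ray to $\widetilde X$, let $\xi$ be its endpoint, and let $\psi$ be half the decrease of $b_\xi$ along its first branch. The sum of $\psi$ over the rays read from all strands telescopes to $\ell(\pi)$. Two rays with the same first $n$ letters have endpoints subtending an angle at most $Ce^{-cn}$ from any point of the first branch. So their values of $\psi$ differ by at most $Ce^{-cn}$. Define $\psi(u)$ using any ray that starts with $u$.

(2) We show by induction on $|u|$ that $N_u(\pi)$ is determined by $x$. Words of length one or two are counted by the weight of a branch. Let $u=awb$. If $a$ is the only letter that can precede $w$, then $N_u=N_{wb}$, and similarly for $b$. Otherwise the four numbers $N_{a'wb'}$ form a $2\times2$ table. Its row and column sums are known by induction, so the difference $N_{a_Lwb_R}-N_{a_Rwb_L}$ is known. One of these two entries vanishes, and this determines the table.

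(3) Let $s,s'$ be the strands over the first letter of $w$ in the two occurrences, and put $\pi'=(s\,s')\circ\pi$. Both $s$ and $s'$ read $w$. By induction on the length, words of length at most $|w|+1$ read from any strand are unchanged. Words of length $|w|+2$ change only for the two predecessors of $s$ and $s'$. This gives the claim on counts. To compare lengths, lift $s$ and $s'$ to the same branch in $\widetilde X$.

Suppose first that $s$ and $s'$ lie on different cycles. These read closed words $U$ and $U'$, with deck transformations $\alpha$ and $\beta$, and $\pi'$ joins them into one cycle $UU'$. The rays $UU\cdots$ and $U'U'\cdots$ begin with $wb$ and $wb'$, where $b\ne b'$. By induction on the length of a prefix, every infinite concatenation of copies of $U$ and $U'$ begins with $w$. It therefore begins with $wb$ if its first factor is $U$, and with $wb'$ if its first factor is $U'$. So the train paths from $\alpha^-$ to $(\alpha\beta)^+$ and from $\beta^-$ to $(\beta\alpha)^+$ contain the crossing pair along $w$. Lemma \ref{lem.cross} and \eqref{eq.product} give $\ell_X(\alpha\beta)\le\ell_X(\alpha)+\ell_X(\beta)-e^{-C|w|}$.

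Suppose next that $s$ and $s'$ lie on one cycle, which reads $U$ from $s$ to $s'$ and $U'$ from $s'$ to $s$. Then $\pi'$ splits it into $U$ and $U'$, with deck transformations $\alpha$ and $\beta$. The strand $s$ is preceded by the last letter of $U'$, and $s'$ by the last letter of $U$. So now the paths from $\beta^-$ to $(\alpha\beta)^+$ and from $\alpha^-$ to $(\beta\alpha)^+$ contain the crossing pair. Exchanging the first two entries of a cross ratio changes its sign. Hence $\ell_X(\alpha)+\ell_X(\beta)\le\ell_X(\alpha\beta)-e^{-C|w|}$.
\end{proof}

By (1), $\ell$ extends to a continuous homogeneous function on $\cC$, and
\begin{equation}\label{eq.approx}
\Big|\ell(x)-\sum_{|u|=n}\psi(u)N_u(x)\Big|\le Ce^{-cn}|x|.
\end{equation}
We write $D(x,y)=\ell(x)+\ell(y)-\ell(x+y)$.

\begin{proposition}\label{prop.convex}
The function $\ell$ is convex on $\cC$. For all $x,y\in\cC$, every crossing pair $u,u'$ along a word $w$, and every $n\ge1$, we have
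\begin{align}
D(x,y)&\ge e^{-C|w|}\min\{N_u(x),N_{u'}(y)\},\label{eq.defect}\\
|\omega(x,y)|&\le \frac{C|x||y|}{n}+e^{Cn}(|x|+|y|)D(x,y).\label{eq.omega}
\end{align}
\end{proposition}

\begin{proof}
By homogeneity and continuity we may take $x$ and $y$ to be integer weights. By Lemma \ref{lem.routing}(3), a shortest routing of $x+y$ reads no crossing pair. By (2) and (1) its length is then $\ell(x+y)$. So every routing of $x+y$ has length at least $\ell(x+y)$. Start from the union of the multicurves of $x$ and $y$, and apply (3) a total of $\min\{N_u(x),N_{u'}(y)\}$ times. This proves \eqref{eq.defect} and convexity.

An intersection point of $x$ and $y$ corresponds to an occurrence of $u$ in $x$ and of $u'$ in $y$, for a crossing pair $u,u'$ along some $w$. It gives $|w|$ pairs of strands lying over a common letter. Each of the at most $2|x||y|$ such pairs comes from at most one intersection point. So the words with $|w|\ge n$ contribute at most $2|x||y|/n$ to $i(x,y)$. There are at most $e^{Cn}$ shorter words, and for each of them $N_u(x)N_{u'}(y)\le e^{Cn}(|x|+|y|)D(x,y)$ by \eqref{eq.defect}. Now apply (T3).
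\end{proof}

\subsection{Cells}
For generic $x$ and $n\ge1$, let $Q_n(x)$ be the set of $y\in\cC$ such that every word of length $2n+1$ occurring in $y$ also occurs in $x$. We call $Q_n(x)$ an \emph{$n$-cell}, and we call the words of length $2n+1$ occurring in $x$ the \emph{words of the cell}. Put $p=N^2$.

\begin{lemma}\label{lem.cells}
The cells have the following properties.
\begin{enumerate}
\item There are at most $Cn^p$ $n$-cells. They cover $\cC$, and a generic weight lies in exactly one of them. For generic $x$ the cells $Q_n(x)$ decrease to the ray through $x$.
\item Each $n$-cell $Q$ is the cone of a complete trivalent track $\sigma$ carried by $\tau$. The identification is linear and preserves integer weights. For each word $u$ of $Q$ the function $N_u$ is the weight of a branch of $\sigma$, and each weight of $\sigma$ is a sum of at most two such functions. A branch of $\sigma$ runs over at most $Cn$ branches of $\tau$. Two paths in $\sigma$ that separate at a switch separate in $\tau$ within $Cn$ further branches.
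\item For each $n$-cell $Q$ there is a linear form $\theta_Q$ with $|\ell(y)-\theta_Q(y)|\le Ce^{-cn}|y|$ on $Q$.
\item Finitely many rational weights, no two of which cross along a word of length at most $2n$, lie in a common $n$-cell.
\end{enumerate}
\end{lemma}

\begin{proof}
(2) Cut the bands of $x$ along the singular leaf issuing from each cusp, for $n$ branches. Since $x$ is generic, no cut runs into a cusp. The resulting sub-bands correspond to the words of $Q$, up to reversal, each lying over its middle letter. There are at most $Cn$ of them, since each step of each cut divides one band. Collapse the sub-bands, erase bivalent switches, and comb each $4$-valent switch into two trivalent ones. This gives $\sigma$, which is obtained from $\tau$ by splits and shifts and gives $x$ positive weights. A weight $y\in Q$ defines the weight $(N_u(y))_u$ on $\sigma$. Conversely, a weight on $\sigma$ defines a lamination carried by $\tau$ that only uses the words of $Q$. Two sub-bands leaving the same switch have different continuations within $n+1$ letters, which gives the last assertion.

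(1) By \eqref{eq.forms} the words of $Q_n(x)$ are determined by the signs at $x$ of at most $(Cn)^N$ linear forms on $\R^N$. There are at most $Cn^{p}$ sign patterns. The cells are closed and contain all generic weights, so they cover $\cC$. If $u$ is a word of $Q$, then $N_u$ agrees on $Q$ with a non-zero rational linear form. So it is positive at every generic point of $Q$, and this gives uniqueness. A weight lying in every $Q_n(x)$ does not cross $x$, so it is a multiple of $x$ by (T4).

(3) This follows from (2) and \eqref{eq.approx}.

(4) Clear denominators and apply Lemma \ref{lem.routing}(2) to the union of the multicurves. Every word of length $2n+1$ occurring in one of the weights occurs in their sum. It therefore occurs in every generic weight close to the sum.
\end{proof}

An $n$-cell $Q$ is \emph{$\eta$-aperiodic} if none of its words has a period at most $\eta n$. In that case two occurrences of a word of $Q$ along a leaf are more than $\eta n$ letters apart. Hence
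\begin{equation}\label{eq.aperiodic}
N_u(y)\le \frac{2|y|}{\eta n}\qquad\text{for all }y\in Q\text{ and }|u|=2n+1,
\end{equation}
and every closed path in the track of $Q$ runs over more than $\eta n$ branches of $\tau$.

\begin{lemma}\label{lem.aperiodic}
For all $n$ and $\eta$, the $n$-cells that are not $\eta$-aperiodic have total measure at most $C\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta\le1/100$. Let $x\in B$ be a generic weight in such a cell. Then a leaf of $x$ follows a periodic train path of least period $r\le\eta n$ for at least $2n+1$ letters. Fix a lift of the periodic path. A \emph{run} is its intersection with a lifted leaf. Runs are finite, since $x$ is minimal and has no closed leaf.

A leaf with a run longer than $r$ enters the run from one side and leaves on the other. Otherwise it would cross its own translate by one period. If such a run were shorter than $2n+1-3r$, we could translate it strictly inside the long run, and the two leaves would cross. So every run longer than $r$ has length at least $3n/2$.

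Let $k$ be the power of two with $r\le k<2r$. Let $u$ consist of the letter preceding the long run, followed by the first $2k$ letters of that run. Each occurrence of $u$ in a leaf starts a run, which has length at least $3n/2$. The first letter of $u$ breaks the periodicity, so two occurrences are at least $n$ letters apart. Thus $u$ is a word of $Q_k(x)$ with $N_u(x)\le2/n$.

Now fix a $k$-cell $Q$ with track $\sigma$. As $u$ ranges over the words of $Q$, there are at most $N$ distinct linear functions $N_u$ on $Q$. Each branch of $\sigma$ lies on a closed train path that uses every oriented branch at most once. So each $N_u$ has maximum at least $c/k$ on the convex body $Q\cap B$. A non-negative affine function on a convex body in $\R^d$ is below $t$ times its maximum on a proportion at most $dt$ of the body. Therefore some $N_u$ is at most $2/n$ on a proportion at most $Ck/n$ of $Q\cap B$. Summing over $Q$, and over the powers of two $k<2\eta n$, completes the proof.
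\end{proof}

\section{From coincidences to linear maps}\label{sec.linear}

\subsection{A Diophantine estimate}
Being convex, $\ell$ has a derivative $d\ell_x$ at almost every $x$.

\begin{lemma}\label{lem.slab}
For every $v\in V$ with $|v|\ge1$ and every $T\ge1$,
\[
m\{x:|d\ell_x(v)|\le e^{-T}\}\le CT^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $|v|=1$ and that $T$ is large. Suppose that $x$ and $x+tv$ both belong to $B$ and to the set in question. By convexity, the slope of $\ell$ on the segment between them is at most $e^{-T}$ in absolute value. So $D(x,x+tv)\le2e^{-T}$. Taking $n=\lfloor cT\rfloor$ in \eqref{eq.omega} gives $|t\,\omega(x,v)|\le C/T$.

The function $\omega(\cdot,v)$ is constant on lines parallel to $v$. By non-degeneracy, the lines on which it has size at most $T^{-1/2}$ fill measure at most $CT^{-1/2}$. Every other line meets our set in a subset of diameter at most $CT^{-1/2}$.
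\end{proof}

We cannot sum this estimate over all short integer vectors, as there are too many of them. The next proof gets around this by testing only one vector per cell.

\begin{proposition}\label{prop.dioph}
There is $b=b(g)\ge2$ with the following property. Given $T$, put $n=\lceil T^b\rceil$, and call an $n$-cell $Q$ \emph{resonant} if there is $v\in\Lambda\setminus\{0\}$ with
\[
|v|\le e^T\qquad\text{and}\qquad|\theta_Q(v)|\le e^{-\sqrt n}.
\]
For all large $T$, the resonant cells have total measure at most $1/T$.
\end{proposition}

\begin{proof}
Let $k$ be large. Remove from $B$ the points of non-differentiability and the points within $e^{-ck/2}$ of the boundary of a $k$-cell, with $c$ as in Lemma \ref{lem.cells}(3). Call the remaining points \emph{$k$-central}. After decreasing $c$, the removed set has measure at most $e^{-ck}$. By Lemma \ref{lem.cells}(3) and convexity, we also have $\|d\ell_x-\theta_Q\|\le e^{-ck}$ at the $k$-central points $x$ of each $k$-cell $Q$.

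Put $M=4p+2$ and $T_j=T^{2M^j}$ for $0\le j\le d$. Define
\[
W_j(x)=\spn\{v\in\Lambda:|v|\le e^T,\ |d\ell_x(v)|\le e^{-T_j}\}.
\]
These subspaces decrease with $j$. We claim that for each $j<d$ the set where $W_{j+1}(x)=W_j(x)\ne0$ has measure at most $CT^{-2}$.

Let $k=\lceil T_j^2\rceil$. Let $Q$ be a $k$-cell containing a $k$-central point at which $W_{j+1}\neq0$, and let $v_Q\ne0$ be one of the vectors in the definition of $W_{j+1}$ at that point. At every $k$-central point $x\in Q$ we have
\[
|d\ell_x(v_Q)|\le e^{-T_{j+1}}+2e^{T-ck}\le e^{-T_j},
\]
so $v_Q\in W_j(x)$. Suppose that $W_{j+1}(x)=W_j(x)$. By Cramer's rule, $v_Q$ is then a combination of at most $d$ of the vectors defining $W_{j+1}(x)$, with coefficients of size at most $e^{CT}$. Hence $|d\ell_x(v_Q)|\le e^{-T_{j+1}/2}$. By Lemma \ref{lem.slab} this holds on a set of measure at most $CT_{j+1}^{-1/2}$. Summing over the cells gives $CT_j^{2p-M/2}\le CT^{-2}$, and the claim follows.

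Outside a set of measure $CT^{-2}$, the dimension of $W_j(x)$ therefore drops at each step until it vanishes. So $W_d(x)=0$ there. Take $b=4M^d+2$. At an $n$-central point $x$ of a resonant cell we have $|d\ell_x(v)|\le e^{-\sqrt n}+e^{T-cn}\le e^{-T_d}$, so that $W_d(x)\ne0$. This proves the proposition.
\end{proof}

\subsection{Finitely many linear maps}
Let $Y$ be as in Theorem \ref{thm.main} and fix a track $\tau'$ on $Y$. We mark the associated objects with a prime, so $d'\le d$.

\begin{proposition}\label{prop.linear}
For every $\ep>0$ there is a finite set $\cA$ of rational linear isomorphisms $V\to V'$ such that the following holds for all large $L$. There are at most $\ep L^d$ integer weights $x\in\cC$ with $|x|\le L$ for which some integer weight $y\in\cC'$ satisfies
\[
|\ell(x)-\ell'(y)|\le\exp\big(-(\log L)^{b+1}\big)\qquad\text{and}\qquad y\notin\{Ax:A\in\cA\}.
\]
\end{proposition}

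\begin{proof}
For a rational isomorphism $A$, let $\Lambda_A=\{(x,Ax)\}\cap(\Lambda\times\Lambda')$, and let the \emph{height} $H(A)$ be the covolume of this lattice in its span. By Minkowski's theorem, $\Lambda_A$ has a basis of vectors of norm at most $CH(A)$. So for $H\ge2$ there are at most $H^C$ maps of height at most $H$, and their inverses have entries with numerators and a common denominator of size at most $H^C$. We also use Blichfeldt's bound: a set of points of a lattice that lies in no affine hyperplane has cardinality at most $C$ times the volume of its convex hull divided by the covolume. In particular,
\begin{equation}\label{eq.height}
\#\{z\in\Lambda_A:|z|\le CL\}\le \frac{C'L^d}{H(A)}\quad\text{if these points span }\Lambda_A\otimes\R.
\end{equation}

Let $t_0$ be a large power of two, and let $\cA$ consist of the maps of height at most $e^{t_0/2}$. For each $x$ to be counted choose one corresponding $y$, and note that $|y|\le CL$. We count the pairs $(x,y)$ in two steps.

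\smallskip\noindent\emph{Step 1: maps of polylogarithmic height.}
Put $T=C_1\log L$, where $C_1$ is a large constant, and $n=\lceil T^b\rceil$. Sort the pairs into at most $Cn^{2p}$ classes, according to a choice of $n$-cells $Q\ni x$ and $Q'\ni y$. Since cells are convex, Proposition \ref{prop.dioph} shows that $Q$ is resonant for at most $CL^d/T+Cn^pL^{d-1}=o(L^d)$ pairs. The classes with fewer than $L^d/(Tn^{2p})$ elements also contain $o(L^d)$ pairs in total.

Consider one of the remaining classes. All its pairs satisfy
\[
|\theta_Q(x)-\theta_{Q'}(y)|\le e^{-cn}.
\]
Choose pairs $(x_i,y_i)$ in the class such that the $y_i$ form a basis of the span of all its $y$'s. For any pair $(x,y)$ in the class there is an integer relation $ay=\sum a_iy_i$, with $a\ne0$ and coefficients of size at most $L^C$. The vector $v=ax-\sum a_ix_i$ lies in $\Lambda$. It has $|v|\le e^T$ if $C_1$ is large, and $|\theta_Q(v)|\le L^Ce^{-cn}\le e^{-\sqrt n}$. As $Q$ is not resonant, $v=0$. So on the class, $x$ is a rational linear function of $y$.

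The $x$'s in the class are too numerous to lie in a hyperplane. Hence $d'=d$, and $y=Ax$ on the class for a rational isomorphism $A$. By \eqref{eq.height}, $H(A)\le CTn^{2p}\le(\log L)^C$. If $d'<d$ we conclude that no class remains, and the proof is finished.

\smallskip\noindent\emph{Step 2: maps of bounded height.}
Let $t\ge t_0$ be a power of two with $e^{t/2}\le(\log L)^C$. We count the pairs with $y=Ax$ for some $A$ with $e^{t/2}<H(A)\le e^t$. This time put $T=C_2t$ and $n=\lceil T^b\rceil$, and sort the pairs according to $(Q,Q',A)$, where $Q$ and $Q'$ are $n$-cells. There are at most $Cn^{2p}e^{Ct}$ classes. The cell $Q$ is resonant for at most $CL^d/T+Cn^pL^{d-1}$ pairs. For a large constant $C_3$, the classes with fewer than $e^{-C_3t}L^d$ elements contain at most $e^{-t}L^d$ pairs in total.

Consider one of the remaining classes. Since $t\le C\log\log L$, its $x$'s lie in no affine hyperplane. By Blichfeldt's bound, $d$ of them have determinant at least $ce^{-C_3t}L^d$. On these vectors, $|\theta_Q(x)-\theta_{Q'}(Ax)|\le CLe^{-cn}$. It follows that
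\[
\|\theta_Q\circ A^{-1}-\theta_{Q'}\|\le e^{Ct-cn}.
\]
Suppose that two such classes $(Q,Q',A_1)$ and $(Q,Q',A_2)$ have $A_1\ne A_2$. Apply $A_1^{-1}-A_2^{-1}$ to a suitable basis vector of $\Lambda'$ and clear denominators. We get $v\in\Lambda\setminus\{0\}$ with $|v|\le e^{Ct}$ and $|\theta_Q(v)|\le e^{Ct-cn}$, where the constants do not depend on $C_2$. If $C_2$ and then $t_0$ are large, this makes $Q$ resonant, a contradiction.

So at most $Cn^{2p}$ classes remain. By \eqref{eq.height}, each has at most $Ce^{-t/2}L^d$ elements. Altogether the number of pairs for this $t$ is at most $CL^d/t+Cn^pL^{d-1}$. Summing over $t$ gives $CL^d/t_0+o(L^d)$, which is less than $\ep L^d$ when $t_0$ is large.
\end{proof}

\section{From linear maps to homeomorphisms}\label{sec.homeo}

In this section $X$ and $Y$ have the same genus, and we put $r=3g-3$. Let $A$ be a rational linear isomorphism between the weight spaces of a track on $X$ and a track on $Y$. An open cone $U$ of weights is \emph{geometric} for $A$ if there are $a>0$ and a homeomorphism $\phi:X\to Y$ such that $Ax$ is a weight representing the lamination $a\phi(x)$ for all $x\in U$.

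\subsection{Maps that preserve disjointness}
We need a theorem of Aramayona and Leininger \cite{AL}. It states that every finite set of curves on $X$ is contained in a finite \emph{rigid} set $\fX$. This means that every injective map from $\fX$ to the set of curves of $X$ which sends disjoint curves to disjoint curves is induced by a homeomorphism. We also fix a finite set of curves $\fX_0$ such that two homeomorphisms that agree on $\fX_0$ agree on every curve. Here curves are essential, simple, and taken up to isotopy.

\begin{lemma}\label{lem.ivanov}
Let $U$ be a non-empty open cone of weights that $A$ maps to weights. Suppose that $i(Ax,Ay)=0$ for all rational $x,y\in U$ with $i(x,y)=0$. Then $U$ contains a non-empty geometric cone.
\end{lemma}

\begin{proof}
Call a curve $\alpha$ \emph{deep} if every non-zero measured lamination with zero intersection with $\alpha$ lies in $U$. We first show that $A\alpha$ is then a multiple of a single curve.

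Let $P$ be a pants decomposition containing $\alpha$. Its curves are linearly independent, so their images are $r$ linearly independent, pairwise disjoint weighted multicurves. The components of these images must form a pants decomposition that spans $A(\spn P)$. In particular, every component of $A\alpha$ lies in $A(\spn P)$.

For $\beta\in P\setminus\{\alpha\}$, choose a curve $\beta'$ that crosses $\beta$, is disjoint from the rest of $P$, and is projectively very close to $\beta$. High twists about $\beta$ provide such curves. If $\beta'$ were a linear combination of the curves of $P$, the coefficient of $\beta$ would be positive. Moving the negative terms to the other side, we would find a weighted multicurve containing $\beta'$ with the same weights as one supported on $P$, contrary to (T1). So replacing $\beta$ by $\beta'$ gives a pants decomposition whose span meets $\spn P$ in $\spn(P\setminus\{\beta\})$. Intersecting over all $\beta$, we see that every component of $A\alpha$ lies in $\R\,A\alpha$, as claimed.

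Thus $A$ induces an injective map on deep curves that preserves disjointness. Let $\lambda\in U$ be generic, and let $\sigma_n$ be the track of its $n$-cell. There are finitely many complete trivalent tracks up to homeomorphism, and $\sigma_{n+1}$ is obtained from $\sigma_n$ by a bounded number of splits and shifts. So we can choose mapping classes $f_n$ such that both $f_n^{-1}\sigma_n$ and $f_n^{-1}f_{n+1}$ range over finite sets.

For a fixed curve $\alpha$, the curve $f_n\alpha$ has bounded intersection number with some curve $\gamma_n$ carried by $\sigma_n$. By Lemma \ref{lem.cells}(1), $\gamma_n$ converges projectively to $\lambda$, and so its length tends to infinity. By (T4), $f_n\alpha$ converges projectively to $\lambda$. The same then holds for any sequence of laminations disjoint from $f_n\alpha$. Hence $f_n\alpha$ is deep for large $n$.

Take a finite rigid set $\fX$ containing $\fX_0$ and all the sets $f_n^{-1}f_{n+1}\fX_0$. For large $n$, the map induced by $A$ agrees on $f_n\fX$ with a homeomorphism $\phi_n:X\to Y$. The maps $\phi_n$ and $\phi_{n+1}$ agree on $f_{n+1}\fX_0$, hence on all curves. So there is one homeomorphism $\phi$ such that $Af_n\alpha$ is proportional to $\phi f_n\alpha$ for all $\alpha\in\fX_0$ and all large $n$.

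In the limit, $\phi\lambda$ is proportional to $A\lambda$, which is an interior weight. Since $\lambda$ is generic, $\phi$ is given near $\lambda$ by a rational linear map $\Phi$. The weights $f_n\alpha$ are rational eigenvectors of $A^{-1}\Phi$. Infinitely many of them lie in a single eigenspace, which is rational and contains $\lambda$. It is therefore the whole space, and $A$ is a multiple of $\Phi$.
\end{proof}

\subsection{Maps that preserve length}
We return to the tracks $\tau$ and $\tau'$.

\begin{proposition}\label{prop.geometric}
Let $A:V\to V'$ be a rational linear isomorphism. Then almost every point of the closed cone
\[
\cK_A=\{x\in\cC:Ax\in\cC',\ \ell'(Ax)=\ell(x)\}
\]
lies in a geometric cone.
\end{proposition}

\begin{proof}
Let $\cK$ be the set of points of $\cK_A$ that lie in no geometric cone, and suppose that $m(\cK)>0$. Let $\kappa>0$ be a small constant depending only on $\tau$ and $\tau'$, specified in Step 2, and write $n'=\lfloor\kappa n\rfloor$. Other constants may now depend on $A$ and $\cK$.

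\smallskip\noindent\emph{Step 1: renormalising on $X$.}
Let $E_n$ be the set of $x$ such that $x$ lies in an $n$-cell, or $Ax$ lies in an $n'$-cell, that is not $\eta$-aperiodic. By Lemma \ref{lem.aperiodic} we can fix $\eta$ so that $m(E_n)\le m(\cK)/10$ for all large $n$. By Lemma \ref{lem.cells}(1) and the martingale convergence theorem, the relative measure of $\cK$ in $Q_n(x)$ tends to $1$ for almost every $x\in\cK$. We can therefore choose $n$-cells $Q_n$ in which the relative measure of $\cK$ tends to $1$ and that of $E_n$ is at most $1/2$. In particular, $Q_n$ is $\eta$-aperiodic.

We now let $n$ run through a subsequence along which the track of $Q_n$ is $f_n\sigma$, for a fixed track $\sigma$ and homeomorphisms $f_n$. Then $f_n$ is a linear bijection $\cC(\sigma)\to Q_n$ that preserves integer weights. By Lemma \ref{lem.cells}(2) and \eqref{eq.aperiodic},
\[
cn|z|\le|f_nz|\le Cn|z|\qquad\text{for }z\in\cC(\sigma).
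\]
So the relative measure of $f_n^{-1}\cK$ in $\cC(\sigma)$ tends to $1$, and that of the complement of $f_n^{-1}E_n$ is at least some $c_1>0$.

\smallskip\noindent\emph{Step 2: transferring flatness to $Y$.}
We prove the following.

\smallskip
\noindent$(*)$\ \emph{Let $\Pi\subset\cC(\sigma)$ be a convex cone such that $f_n\Pi$ lies in a $k_n$-cell, where $k_n\ge n$. Let $z_1,z_2$ be rational interior points of $\Pi$. Then for large $n$ the vectors $Af_nz_1$ and $Af_nz_2$ lie in $\cC'$ and cross along no word of length at most $2\kappa k_n$.}
\smallskip

Let $\theta_n$ be the linear form of that $k_n$-cell, and let $z$ be an interior point of $\Pi$. Take a ball centred at $z$ and contained in $\Pi$. The function $h_n=(\ell'\circ A-\theta_n)\circ f_n$ is convex on the convex set where it is defined. At the points of $f_n^{-1}\cK$ in the ball it satisfies $|h_n|\le\delta_n$, where $\delta_n=C_zne^{-ck_n}$.

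For large $n$ these points fill almost all of the ball, so their convex hull contains the concentric ball of half the radius. There $h_n$ is defined and at most $\delta_n$. Choosing $z_0\in f_n^{-1}\cK$ close to $z$, we also get
\[
h_n(z)\ge2h_n(z_0)-h_n(2z_0-z)\ge-3\delta_n.
\]
Applying this to $z_1$, $z_2$ and $z_1+z_2$ gives $D'(Af_nz_1,Af_nz_2)\le C_{z_1,z_2}ne^{-ck_n}$. The weights $Af_nz_i$ have bounded denominators. So if they cross along $w$, then \eqref{eq.defect} gives $D'(Af_nz_1,Af_nz_2)\ge c_{z_1,z_2}e^{-C|w|}$. The constants in both exponents depend only on $\tau$ and $\tau'$. This proves $(*)$ with $\kappa=c/4C$.

\smallskip\noindent\emph{Step 3: renormalising on $Y$.}
Let $U$ be the interior of a cone spanned by finitely many rational interior points of $\cC(\sigma)$, chosen so that the complement of $U$ has relative measure less than $c_1$. By $(*)$ with $\Pi=\cC(\sigma)$ and $k_n=n$, and by Lemma \ref{lem.cells}(4), the cone $Af_nU$ lies in an $n'$-cell $Q'_n$ for large $n$. There is $z\in U$ with $f_nz\notin E_n$, so $Q_n'$ is $\eta$-aperiodic.

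Pass to a subsequence along which the track of $Q'_n$ is $f'_n\sigma'$ for a fixed track $\sigma'$. By \eqref{eq.aperiodic}, the linear maps $(f'_n)^{-1}Af_n$ are uniformly bounded on $U\cap\{|z|\le1\}$. They have bounded denominators, so they take finitely many values. Passing to a further subsequence, we may assume that they all equal one map $A_\infty$. It sends $U$ into $\cC(\sigma')$.

\smallskip\noindent\emph{Step 4: $A_\infty$ preserves disjointness.}
Let $x,y\in U$ be rational with $i(x,y)=0$. Suppose that $A_\infty x$ and $A_\infty y$ cross along a word $W$ of $\sigma'$. Let $k$ be a large integer. By Lemma \ref{lem.cells}(4), applied to $\sigma$, some $k$-cell $\Pi$ of $\sigma$ contains both $x$ and $y$.

Points of $\Pi$ can only cross along words of $\sigma$ of length at least $2k$. Such a word contains at least $ck$ successive closed paths, and each of these runs over more than $\eta n$ branches of $\tau$ after applying $f_n$. So points of $f_n\Pi$ can only cross along words of $\tau$ of length at least $ckn$. By Lemma \ref{lem.cells}(4), $f_n\Pi$ lies in a $k_n$-cell with $k_n\ge c_2kn$, where $c_2$ does not depend on $k$ or $n$.

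Choose rational interior points $z_1,z_2$ of $\Pi$, lying in $U$ and so close to $x,y$ that $A_\infty z_1$ and $A_\infty z_2$ still cross along $W$. By Lemma \ref{lem.cells}(2), the weights $Af_nz_i=f'_nA_\infty z_i$ cross along a word of $\tau'$ of length at most $C|W|n$, with $C$ independent of $k$ and $n$. If $k$ is large, this contradicts $(*)$.

\smallskip
By Lemma \ref{lem.ivanov} there is a non-empty cone $U_0\subset U$ that is geometric for $A_\infty$. Then $f_nU_0$ is geometric for $A$. It meets $\cK$ for large $n$, by Step 1, and this contradicts the definition of $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $q=b+2$, and cover $\ML(X)$ and $\ML(Y)$ by finitely many cones. It is enough to treat the pairs $(\gamma,\gamma')$ represented by weights $(x,y)$ on one pair of tracks $\tau,\tau'$. After replacing $L$ by $CL$ we may count those with $|x|\le L$. We discard the $O(L^{d/2})$ curves with $|x|\le\sqrt L$. For the others, \eqref{eq.close} implies the inequality in Proposition \ref{prop.linear} when $L$ is large. So for all but $\ep L^d$ of them, every partner $y$ is of the form $Ax$, with $A$ in a finite set $\cA$. If the genera differ then $\cA$ is empty and we are done.

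Fix $A\in\cA$ and $\delta>0$. By Proposition \ref{prop.geometric} there is a finite union $O$ of geometric cones with $m(\cK_A\setminus O)<\delta$. The compact sets
\[
\{z\in B\setminus O:Az\in\cC',\ |\ell(z)-\ell'(Az)|\le1/L\}
\]
decrease to $B\cap\cK_A\setminus O$ as $L\to\infty$. So they eventually lie in a fixed finite union of cubes of total volume less than $2\delta$. Hence at most $C\delta L^d$ of our weights $x$ lie outside $O$ and have partner $Ax$.

If $x\in O$ and $y=Ax$, then $\gamma'=a\phi(\gamma)$ as measured laminations, where $\phi$ belongs to one of the finitely many cones making up $O$. Thus $\gamma'$ is homotopic to $\phi(\gamma)$. Let $F$ consist of these homeomorphisms, for all $A\in\cA$ and all pairs of tracks. Taking $\ep$, and then $\delta$, small enough proves the theorem.
\end{proof}

\section{Applications}\label{sec.app}

\subsection{Rigidity piece by piece}
We use Mirzakhani's theorem \cite{mirzakhani} that the measures $L^{-d}\sum_{\gamma}\delta_{\gamma/L}$ on $\ML(X)$, where the sum is over all simple closed curves, converge to a positive multiple of the Thurston measure.

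\begin{proof}[Proof of Corollary \ref{cor.pieces}]
(1) Apply Theorem \ref{thm.main} with $\ep$ smaller than the upper limit of the given count divided by $L^d$. Then $F$ is not empty, so the genera agree. Moreover, the curves in $\bigcup_{\phi\in F}\cK_\phi$ have positive upper density. This set is a closed cone, so it has positive measure.

(2) Given $\ep$, take $F$ from Theorem \ref{thm.main}, and let $O$ be the open cone complementary to $\bigcup_{\phi\in F}\cK_\phi$. Every curve in $O$ has a partner of the same length on $Y$, and this partner is not its image under any $\phi\in F$. So $O$ contains at most $\ep L^d$ curves of length at most $L$. By equidistribution, $O\cap\{\ell_X<1\}$ has measure at most $C\ep$. Now let $\ep\to0$.
\end{proof}

\subsection{Hyperbolic surfaces}
We use the following results of Bonahon \cite{bon1,bon2}. Let $\lambda$ be a measured lamination whose support is maximal. The tangent vectors to $\ML$ at $\lambda$ are the transverse cocycles on that support. The derivative of hyperbolic length in the direction of a cocycle is its Thurston pairing with the shearing cocycle of the metric. This pairing is non-degenerate, and the shearing cocycle determines the point of Teichm\"uller space.

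\begin{proof}[Proof of Corollary \ref{cor.hyp}]
Suppose that the count is not $o(L^{6g-6})$. By Corollary \ref{cor.pieces}(1), some $\cK_\phi$ has positive measure. Choose a generic density point $\lambda$ of $\cK_\phi$ at which both $\ell_X$ and $\ell_Y\circ\phi$ are differentiable. Their derivatives at $\lambda$ agree. So the metrics $X$ and $\phi^*Y$ have the same shearing cocycle on the support of $\lambda$, and $\phi$ is isotopic to an isometry. For the last assertion, label the surfaces so that $X$ has the larger genus and use Mirzakhani's count.
\end{proof}

\subsection{Isospectral families}
The construction places a small bump at one of two symmetric positions, chosen so that no simple geodesic can see both.

\begin{proof}[Proof of Theorem \ref{thm.flex}]
Let $\gm$ be a hyperbolic metric with an orientation reversing isometric involution $\iota$. Call a point \emph{private} if it lies on exactly one complete simple geodesic. By \cite{BS}, the unit segments of complete simple geodesics can be covered, for every $n$, by polynomially many families of diameter at most $Ce^{-cn}$. So the points at which a given geodesic is crossed by a simple one, at an angle bounded below, form a null set. Hence almost every point of a complete simple geodesic is private.

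Choose minimal and maximal geodesic laminations $\lambda_j$, for $1\le j\le\infty$, such that $\lambda_j\to\lambda_\infty$ in the Hausdorff topology and all the $\lambda_j$ and $\iota\lambda_j$ are distinct. Supports of suitable generic weights have these properties. Choose private points $p_j\in\lambda_j$ with $p_j\to p_\infty$. Distinct minimal laminations share no leaf, so $p_j$ lies on none of the other laminations.

For $j<\infty$ take a closed disc $D_j$ about $p_j$ that misses the compact set $\bigcup_{k\ne j}\lambda_k\cup\bigcup_k\iota\lambda_k$. We choose the discs so that their radii tend to zero and all the $D_j$ and $\iota D_j$ are disjoint. Then $\lambda_j$ is at a positive distance $3\rho_j$ from the closure $\Sigma_j$ of $\bigcup_{k\ne j}D_k\cup\bigcup_k\iota D_k$.

Consider a Hausdorff limit of simple closed geodesics passing closer and closer to $p_j$. It is a lamination containing the leaf of $\lambda_j$ through $p_j$, so it equals $\lambda_j$. After shrinking the discs, which only shrinks the sets $\Sigma_j$, we may therefore assume the following. Every geodesic in the set $\cU_j$ of simple closed geodesics meeting $D_j$ stays at distance at least $2\rho_j$ from $\Sigma_j$. In particular, the sets $\cU_j$ and $\iota\cU_j$ are pairwise disjoint.

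Choose smooth functions $u_j\ge0$ supported in $D_j$ with $u_j(p_j)>0$. We take them so small that each closed geodesic of $e^{2u_j}\gm$ lies within $\rho_j$ of the homotopic geodesic of $\gm$, and so that $\sum_ju_j$ converges and is as small as we wish in the $C^\infty$ topology. For $s\in\{0,1\}^{\mathbb N}$ define the negatively curved metric
\[
\gm_s=\exp\Big(2\sum_ju_j\circ\iota^{s_j}\Big)\gm.
\]

Let $\gamma\in\cU_j$. Its geodesic for $e^{2u_j}\gm$ misses all the other discs. So the $\gm_s$-length of $\iota^{s_j}\gamma$ equals the $e^{2u_j}\gm$-length of $\gamma$. Any simple closed $\gm$-geodesic outside $\bigcup_j\iota^{s_j}\cU_j$ misses all the discs that carry a bump, so it keeps its length. Given $s$ and $s'$, apply $\iota$ to the curves in $\cU_j\cup\iota\cU_j$ whenever $s_j\ne s'_j$, and fix all other curves. This bijection of the set of simple curves takes $\gm_s$-lengths to $\gm_{s'}$-lengths, which proves (1).

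Finally, $\lambda_j$ is a Hausdorff limit of simple closed geodesics, so some $\gamma\in\cU_j$ meets $\{u_j>0\}$. Its $\gm_s$-length exceeds its $\gm$-length when $s_j=0$, and equals it when $s_j=1$. Thus the metrics $\gm_s$ have pairwise distinct marked simple length spectra. There are only countably many isotopy classes of homeomorphisms, so uncountably many of these spectra are pairwise inequivalent. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALLM} T.~Aougab, M.~Lahn, M.~Loving and N.~Miller, Unmarked simple length spectral rigidity for covers. arXiv:2210.16706.

\bibitem{ALLX} T.~Aougab, M.~Lahn, M.~Loving and Y.~Xiao, Characterizing covers via simple closed curves. arXiv:2006.16988.

\bibitem{AL} J.~Aramayona, C.~J.~Leininger, Exhausting curve complexes by finite rigid sets. \textit{Pacific J. Math.} \textbf{282} (2016), 257--283.

\bibitem{BCK} H.~Baik, I.~Choi and D.~M.~Kim, Simple length spectra as moduli for hyperbolic surfaces and rigidity of length identities. arXiv:2012.05652.

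\bibitem{BLS} L.~Battista, N.~Le~Quellec and J.~Souto, A theorem of Wolpert, and some variations. arXiv:2607.12977.

\bibitem{BS} J.~S.~Birman, C.~Series, Geodesics with bounded intersection number on surfaces are sparsely distributed. \textit{Topology} \textbf{24} (1985), 217--225.

\bibitem{BP} E.~Bombieri, J.~Pila, The number of integral points on arcs and ovals. \textit{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{bon1} F.~Bonahon, Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form. \textit{Ann. Fac. Sci. Toulouse Math.} \textbf{5} (1996), 233--297.

\bibitem{bon2} F.~Bonahon, Geodesic laminations with transverse H\"older distributions. \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{30} (1997), 205--240.

\bibitem{BuS} P.~Buser, K.-D.~Semmler, The geometry and spectrum of the one holed torus. \textit{Comment. Math. Helv.} \textbf{63} (1988), 259--274.

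\bibitem{CR} S.~Cantrell, E.~Reyes, Marked length spectrum rigidity from rigidity on subsets. \textit{Int. Math. Res. Not.} (2025).

\bibitem{croke} C.~B.~Croke, Rigidity for surfaces of nonpositive curvature. \textit{Comment. Math. Helv.} \textbf{65} (1990), 150--169.

\bibitem{HOP} Y.~Huang, K.~Ohshika and A.~Papadopoulos, The infinitesimal and global Thurston geometry of Teichm\"uller space. arXiv preprint, 2021.

\bibitem{kerckhoff} S.~P.~Kerckhoff, Simplicial systems for interval exchange maps and measured foliations. \textit{Ergodic Theory Dynam. Systems} \textbf{5} (1985), 257--271.

\bibitem{MGT} D.~Mart\'inez-Granado, D.~P.~Thurston, From curves to currents. \textit{Forum Math. Sigma} \textbf{9} (2021), e77.

\bibitem{masur} H.~Masur, Interval exchange transformations and measured foliations. \textit{Ann. of Math.} (2) \textbf{115} (1982), 169--200.

\bibitem{maungchang} R.~Maungchang, The Sunada construction and the simple length spectrum. arXiv:1111.4317.

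\bibitem{MP} G.~McShane, H.~Parlier, Multiplicities of simple closed geodesics and hypersurfaces in Teichm\"uller space. \textit{Geom. Topol.} \textbf{12} (2008), 1883--1919.

\bibitem{MR} G.~McShane, I.~Rivin, A norm on homology of surfaces and counting simple geodesics. \textit{Internat. Math. Res. Notices} (1995), no.~2, 61--69.

\bibitem{mirzakhani} M.~Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces. \textit{Ann. of Math.} (2) \textbf{168} (2008), 97--125.

\bibitem{mosher} L.~Mosher, Train track expansions of measured foliations. Monograph, 2003.

\bibitem{otal} J.-P.~Otal, Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative. \textit{Ann. of Math.} (2) \textbf{131} (1990), 151--162.

\bibitem{pan} H.~Pan, Local rigidity of the Teichm\"uller space with the Thurston metric. \textit{Sci. China Math.} \textbf{66} (2023).

\bibitem{PH} R.~C.~Penner, J.~L.~Harer, \textit{Combinatorics of train tracks}. Annals of Mathematics Studies \textbf{125}, Princeton University Press, 1992.

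\bibitem{sunada} T.~Sunada, Riemannian coverings and isospectral manifolds. \textit{Ann. of Math.} (2) \textbf{121} (1985), 169--186.

\bibitem{vigneras} M.-F.~Vign\'eras, Vari\'et\'es riemanniennes isospectrales et non isom\'etriques. \textit{Ann. of Math.} (2) \textbf{112} (1980), 21--32.

\bibitem{wolpert} S.~Wolpert, The length spectra as moduli for compact Riemann surfaces. \textit{Ann. of Math.} (2) \textbf{109} (1979), 323--351.

\end{thebibliography}
\end{document}
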